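\documentclass[10pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\title[Colored Khovanov homology and knot Floer homology]{Colored Khovanov Homology, Knot Floer Homology, and the Seifert Genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Kh}{\widetilde{Kh}}
\newcommand{\HFK}{\widehat{HFK}}
\newcommand{\HFL}{\widetilde{HFL}{}'}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\ba}{\boldsymbol{\alpha}}
\newcommand{\bb}{\boldsymbol{\beta}}
\newcommand{\cK}{\mathcal{K}}

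\begin{document}

\begin{abstract}
Let $K\subset S^3$ be a knot and $\overline K$ its mirror. For every $n\geq 1$ we construct a $\delta$--graded spectral sequence from the reduced $n$--colored Khovanov homology of $\overline K$ to the knot Floer homology of $K$, graded by $\bM-n\bA$. Hence the homological width of the colored homology is at least $2(n-1)g(K)+1$. This proves, color by color, an inequality that Grigsby and Wehrli conjectured asymptotically. We also construct a spectral sequence to the knot Floer homology of the connected sum of $n$ copies of $K$, and show that it collapses for all two-bridge knots.
\end{abstract}
\maketitle

\section{Introduction}

Khovanov homology and Heegaard Floer homology are joined by a number of spectral sequences. The first, due to Ozsv\'ath and Szab\'o \cite{OSdouble}, converges to the Floer homology of the double branched cover $\boldsymbol\Sigma(S^3,K)$. Grigsby and Wehrli extended it to the groups $\Kh_n(K)$, with which Khovanov \cite{Kh} categorified the reduced $n$--colored Jones polynomial.

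\begin{theorem}\label{thm:GW}\cite[Theorem 1.2]{GW}
For each $n\geq1$ there is a spectral sequence from $\Kh_n(\overline K)$ to
\[
HF_n(K):=\begin{cases}
\widehat{HF}(\boldsymbol\Sigma(S^3,K)) & \text{if $n=1$},\\
\HFK(\boldsymbol\Sigma(S^3,K),\widetilde K) & \text{if $n>1$ is odd},\\
\HFK(S^3,K\# K^r) & \text{if $n$ is even}.
\end{cases}
\]
\end{theorem}

Here $\widetilde K$ is the lift of $K$ and $K^r$ is its reverse. All homology groups in this paper have coefficients in $\Z_2$.

Theorem \ref{thm:GW} leaves two things to be desired.
\begin{enumerate}
\item It does not compare the gradings of the two theories. Grigsby and Wehrli conjectured such a comparison, and showed that it would give an asymptotic bound on the genus \cite[Section 7]{GW}.
\item The rank of its target does not grow with $n$.
\end{enumerate}
We address both. Write $\delta=j/2-i$, where $i$ and $j$ are the homological and quantum gradings. Write $\bM$ and $\bA$ for the Maslov and Alexander gradings on $\HFK(K)=\HFK(S^3,K)$.

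\begin{theorem}\label{thm:Graded}
For every knot $K\subset S^3$ and every $n\geq1$ there is a $\delta$--graded spectral sequence with
\[
E^2=\Kh_n(\overline K),\qquad E^\infty\cong\HFK(K).
\]
Every differential lowers $\delta$ by one, and on $E^\infty$ we have $\delta=\bM-n\bA$ up to an overall shift.
\end{theorem}

Once $n$ exceeds the span of the Maslov gradings, $\bM-n\bA$ separates all the bigradings of $\HFK(K)$. Thus the whole bigraded group appears as a subquotient of $\Kh_n(\overline K)$.

\begin{theorem}\label{thm:Tensor}
Let $n=n_0+n_1+\dots+n_r$, where $n_0\geq0$ and the other $n_s$ are positive. There is a spectral sequence from $\Kh_n(\overline K)$ to
\[
\HFK(K)^{\otimes n_0}\otimes HF_{n_1}(K)\otimes\dots\otimes HF_{n_r}(K).
\]
In particular, there is one to $\HFK(\#^nK)$. If $K$ is a two-bridge knot, this last one collapses, and $\dim\Kh_n(K)=\det(K)^n$ for all $n$.
\end{theorem}

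The spectral sequences of Theorem \ref{thm:Tensor} are concatenations of finitely many spectral sequences of filtered complexes, each starting where the previous one ends.

Let $hw=\max\delta-\min\delta+1$ denote homological width.

\begin{corollary}\label{cor:Genus}
For every knot $K$ and every $n\geq1$,
\[
hw(\Kh_n(K))\geq 2(n-1)\,g(K)+1 .
\]
In particular, both inequalities of \cite[Corollary 7.3]{GW} hold unconditionally.
\end{corollary}

\begin{proof}
Put $g=g(K)$. By \cite{OSgenus}, $\HFK(\overline K)$ is nonzero in some bigrading $(\bM,\bA)=(m,g)$. By symmetry \cite{OSknot} it is also nonzero in $(m-2g,-g)$. The two values of $\bM-n\bA$ differ by $2(n-1)g$. Apply Theorem \ref{thm:Graded} to $\overline K$.
\end{proof}

\begin{corollary}\label{cor:Rank}
For every $n\geq1$, the dimension of $\Kh_n(K)$ is $1$ for the unknot, $3^n$ for the two trefoils, and at least $5^n$ for every other knot.
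\end{corollary}

\begin{proof}
The dimension of $\HFK(K)$ is odd. It equals $1$ only for the unknot \cite{OSgenus} and $3$ only for the trefoils \cite{HW}. Apply Theorem \ref{thm:Tensor}.
\end{proof}

The case $n=1$ of Theorem \ref{thm:Graded} is due to Dowlin \cite{Dowlin} over $\mathbb Q$ and to Nahm \cite{Nahm} over $\Z_2$. The combination $\bM-n\bA$ is visible in Hedden's formulas for cables \cite{Hedden}, and it also grades Dowlin's $\mathfrak{sl}_n$--like Floer invariants \cite{DowlinN}. Xie \cite{Xie} constructed an instanton analogue of the tangle spectral sequence behind Theorem \ref{thm:GW}. Theorem \ref{thm:Tensor} is an $\mathfrak{sl}_2$ counterpart of the exponential growth property of colored HOMFLY-PT homology; see \cite{GGS} for that conjecture and \cite{Wedrich,Conners} for results on it.

We now describe the methods. For Theorem \ref{thm:Graded} we abandon the branched cover, whose Maslov grading turns out not to match $\delta$ (Proposition \ref{prop:False}). We work in $S^3$, with the $n$--cable of $K$ together with a meridional circle $B$ around it. The theorem then follows from two results:
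\begin{itemize}
\item a bigraded spectral sequence from the annular Khovanov homology of any link to a Floer homology of that link together with its axis (Theorem \ref{thm:Annular});
\item a computation of this Floer homology for the cable, in an extremal Alexander grading of $B$ (Theorem \ref{thm:Cable}).
\end{itemize}
The first is proved by filtering Nahm's cube of resolutions, as Roberts \cite{Roberts} filtered that of Ozsv\'ath and Szab\'o. This step uses Nahm's construction, and not only the statement of his theorem. The features we need are listed in Theorem \ref{thm:Nahm}.

Theorem \ref{thm:Tensor} is independent of that step. Its spectral sequence comes from the deformation of Batson and Seed \cite{BS}. The collapse comes from a skein argument with Hogancamp's finite projectors \cite{Hog}.

Section \ref{sec:Background} collects background. Sections \ref{sec:Annular} and \ref{sec:Cable} prove Theorem \ref{thm:Graded}, and Sections \ref{sec:Split} and \ref{sec:TwoBridge} prove Theorem \ref{thm:Tensor}. Section \ref{sec:Maslov} returns to the grading conjecture of \cite{GW}.

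\section{Khovanov and Floer Homology Background}\label{sec:Background}

\subsection{The Khovanov functor}
We consider tangle diagrams with $n$ endpoints at the top and $n$ at the bottom. As in \cite{GW}, a crossingless diagram \emph{backtracks} if one of its arcs has both ends on the same side.

\begin{definition}
For a crossingless diagram $S$, put $V(S)=0$ if $S$ backtracks. Otherwise put $V(S)=\Z_2[x_C]/(x_C^2)$, with one variable for each closed component $C$, and set $x_C=0$ when $C$ is an arc. A dot on $C$ acts by $x_C$. A saddle merging $C$ and $C'$ identifies $x_C$ with $x_{C'}$, and the reverse saddle is multiplication by $x_C+x_{C'}$. All other saddles act by zero.
\end{definition}

This is an additive functor on Bar-Natan's category of dotted cobordisms \cite{BN}; see \cite[Section 5]{Kh} and \cite[Section 5.2]{GW}. Applied to the cube of resolutions of a tangle $T$, it gives a bigraded complex $CV(T)$ with homology $V(T)$. We use Khovanov's conventions for resolutions. Thus $\Kh_n(K)=V(T^n)$, where $T^n$ is the $n$--cable of $K$ cut open at a point.

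Stacking tangles corresponds to tensoring their complexes, and $CV$ of a braid is one-dimensional. In particular, the framing of the cable affects $V(T^n)$ only by a grading shift.

Now let $L$ be a link in the complement of an unknotted axis $B$, drawn in an annulus. The Khovanov chain group of a resolution is $\Z_2[x_C]/(x_C^2)$, with one variable for each circle. Suppose there are $m$ essential circles. A monomial containing $e$ of their variables has \emph{annular degree} $k=m-2e$. No edge map increases $k$, and the $k$--preserving part of every edge map is nonzero. These parts define the annular Khovanov homology $AKh(L)$ \cite{APS,Roberts}.

Suppose $L$ is the closure of $T$. Then $m\leq n$, with equality exactly for the resolutions of $T$ that do not backtrack. Comparing edge maps (cf.\ \cite{GWnat}) gives, up to a grading shift,
\begin{equation}\label{eq:top}
AKh(L)_{k=\pm n}\cong V(T),\qquad AKh(L)_{k}=0\ \text{ for }|k|>n .
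\end{equation}

\subsection{Unoriented link Floer homology}
We follow \cite[Section 2]{Nahm}, writing $x_p$ for his $U_p^{1/2}$. Take an admissible Heegaard diagram $(\Sigma,\ba,\bb)$ for a link in $S^3$, with one pair of basepoints $(w_p,z_p)$ on each component. We also allow \emph{free} pairs, which consist of two adjacent basepoints off the link.

The complex $CF^-(\ba,\bb)$ is freely generated by $\mathbb T_\alpha\cap\mathbb T_\beta$ over a polynomial ring. The ring has a variable $x_p$ for each pair on the link and a variable $x_p^2$ for each free pair. A disk $\phi$ is counted with weight $\prod_p x_p^{n_{w_p}(\phi)+n_{z_p}(\phi)}$. There is a relative grading in which $x_p$ has degree $-1$ and
\[
\gr(\bx)-\gr(\by)=\mu(\phi)-\sum_p\bigl(n_{w_p}(\phi)+n_{z_p}(\phi)\bigr),\qquad \phi\in\pi_2(\bx,\by).
\]

One component is distinguished, and carries the pair $p=0$. Setting $x_0=0$ and taking homology defines $\HFL$. This group splits according to the relative Alexander grading $a$ of the distinguished component,
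\[
a(\bx)-a(\by)=n_{z_0}(\phi)-n_{w_0}(\phi).
\]
For a knot, $\HFL=\HFK$ and $\gr=\bM-\bA$. All these complexes are specializations of the link Floer complex of \cite{OSlink}.

\subsection{Nahm's cube of resolutions}
Let $\mathcal L\subset S^3$ be a link with a distinguished component. Fix $c$ disjoint balls which miss that component, each meeting $\mathcal L$ in a crossing. For $v\in\{0,1,\infty\}^c$ let $\mathcal L_v$ be the corresponding resolution. Here $\infty$ leaves a crossing alone, and $0,1$ are Khovanov's resolutions of the mirror crossing.

Add auxiliary arcs to the union of $\mathcal L$ and the balls, so that a regular neighborhood $H$ of the result is bounded by a Heegaard surface $\Sigma$. The tubes of $\Sigma$ around the auxiliary arcs and around the distinguished component will be called \emph{passive}. The next statement summarizes the construction by which \cite[Theorem 1.2]{Nahm} is proved. Nahm carries it out for links in an arbitrary $3$--manifold, so the resolutions need not be planar.

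\begin{theorem}[Nahm \cite{Nahm}]\label{thm:Nahm}
There are basepoint pairs on $\Sigma$, attaching curves $\bb_v$ for $H$, and chains $\theta\in CF^-(\bb_v,\bb_{v'})$, chosen in terms of the $\bb_v$ and their polygon maps alone, with the following properties. Let $\ba$ be attaching curves for the complement of $H$ which make the diagram admissible and avoid the short arcs joining the paired basepoints.
\begin{enumerate}
\item $(\Sigma,\ba,\bb_v)$ is a diagram for $\mathcal L_v$. On the passive tubes the $\bb_v$ are small translates of one system of meridians. The points $w_0,z_0$ lie on the two sides of the meridian of the distinguished component.
\item Counting polygons with corners at the $\theta$ defines a differential on
\[
X^-=\bigoplus_{v\in\{0,1\}^c}CF^-(\ba,\bb_v),
\]
filtered by the cube. It also defines a chain of quasi-isomorphisms relating $X^-$ to the complex of $\mathcal L$, and these remain quasi-isomorphisms when $x_0=0$. The distinguished pair enters the counts through the factor $x_0^{n_{w_0}+n_{z_0}}$. The gradings $\gr$ can be normalized so that every polygon contributes with degree $-1$ to the differentials and degree $0$ to the quasi-isomorphisms.
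\item Suppose the balls are all the crossings of a planar diagram. Then the $E^1$ page of $X^-/(x_0)$ is the reduced Khovanov complex of $\overline{\mathcal L}$. The variable of each circle acts as a dot, and $\gr=\delta$ up to a shift.
\end{enumerate}
\end{theorem}

\section{Spectral Sequence from Annular Khovanov to Link Floer}\label{sec:Annular}

\begin{theorem}\label{thm:Annular}
Let $L$ be a link in the complement of an unknot $B$, and distinguish the component $B$ of $L\cup B$. There is a bigraded spectral sequence with $E^2=AKh(\overline L)$ and $E^\infty\cong\HFL(L\cup B)$. Up to overall shifts, $a=k/2$ and $\gr=\delta-k/2$.
\end{theorem}

\subsection{Three complexes from one diagram}
Apply Theorem \ref{thm:Nahm} to $L\cup B$, with one ball at each crossing of an annular diagram of $L$. Include among the auxiliary arcs two small unknotted loops $U_w,U_z$ attached to $B$. They stabilize $\Sigma$ twice. We put one stabilization next to $w_0$ and the other next to $z_0$, each with its own cancelling $\alpha$--curve. Any isotopy needed for admissibility is performed away from them.

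Move the distinguished pair to the two sides of the meridian of $U_w$. The same curves now form a diagram as in Theorem \ref{thm:Nahm} for the split link $L\sqcup U_w$, and the tube around $B$ has become auxiliary. Both new basepoints lie in the same region of the diagram as $w_0$. Similarly, we can move the pair to $U_z$, and so into the region of $z_0$.

The points $w_0$ and $z_0$ are joined by an arc which runs along the tube around $B$ and meets no curve of any $\bb_v$. So all three placements give identical complexes and polygon maps among the $\bb_v$, and the same chains $\theta$ serve for all three. The three complexes $X^-$ therefore count the same polygons, with the respective factors
\[
x_0^{n_{w_0}+n_{z_0}},\qquad x_0^{2n_{w_0}},\qquad x_0^{2n_{z_0}} .
\]
Here and below $w_0,z_0$ denote the original points. Let $X$, $X^w$, $X^z$ be the results of setting $x_0=0$, and let $X_v$, $X^w_v$, $X^z_v$ be their vertex complexes. The homology of $X$ is $\HFL(L\cup B)$. By Theorem \ref{thm:Nahm}(3), the $E^1$ page of both $X^w$ and $X^z$ is the unreduced Khovanov complex of $\overline L$.

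Let $\gr$ and $\gr^w$ be the gradings of $X$ and $X^w$, and put $a=\gr^w-\gr$. By Theorem \ref{thm:Nahm}(2), every polygon counted from $\bx$ to $\by$ satisfies
\[
a(\bx)-a(\by)=n_{z_0}-n_{w_0}.
\]
Thus $a$ extends the Alexander grading of $B$ at each vertex. It is a grading on $X$, and the quasi-isomorphisms preserve it. Moreover $a$ is a filtration on $X^w$, and $-a$ is a filtration on $X^z$. In both cases the associated graded complex is $X$.

\subsection{Vertices and edges}

\begin{lemma}\label{lem:Vertex}
For each $v\in\{0,1\}^c$ there is a constant $o_v$ such that
\begin{enumerate}
\item $a$ induces the filtration $k/2+o_v$ on $H_*(X^w_v)$, and
\item $-a$ induces the filtration $k/2-o_v$ on $H_*(X^z_v)$.
\end{enumerate}
In both cases the associated graded group is $H_*(X_v)$.
\end{lemma}

\begin{proof}
The link $L_v\cup B$ is a connected sum along $B$. The summands are a Hopf link for each essential circle and a two-component unlink for each inessential circle. We use the invariance, connected sum and stabilization results of \cite{OSlink}. They show that $X^w_v$ is filtered homotopy equivalent, over its polynomial ring, to a tensor product of the following complexes.

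A free pair contributes the cone of $x^2$ on $\Z_2[x^2]$, with homology $\Z_2$. An inessential circle contributes the cone of $x^2$ on $\Z_2[x]$. Its homology is $\Z_2[x]/(x^2)$, in a single filtration level.

An essential circle contributes the complex of the genus zero diagram of the Hopf link. This has four generators over $\Z_2[x]$, with
\[
\partial r=x\,s+s',\qquad \partial r'=x\,s' .
\]
The term $s'$ in $\partial r$ comes from the bigon covering $z_0$, and lowers $a$ by one. The homology is $\Z_2[x]/(x^2)$, where $1=[s]$ and $x=[s']$. The homology of the associated graded complex has basis $s,s'$. So the filtration spectral sequence collapses, and $x$ lies one level below $1$.

This gives the first filtration up to a constant. There is no ambiguity in comparing with the Khovanov chain group, because a graded cyclic module over these rings has no nontrivial graded automorphism. The same argument applies to $X^z_v$. The two constants are opposite, since they are the midpoints of the ranges of $a$ and of $-a$ on $H_*(X_v)$.
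\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Annular}]
Let $v\to v'$ be an edge of the cube. The edge map $f\colon X^w_v\to X^w_{v'}$ does not increase $a$. On homology it is a Khovanov edge map, whose $k$--preserving part is nonzero. Hence $o_{v'}\leq o_v$. The same reasoning in $X^z$ gives $-o_{v'}\leq -o_v$. So $o_v$ is independent of $v$, and we may take it to be zero.

The edge map of $X$ is the associated graded map of $f$. The filtration spectral sequences collapse at both vertices. Therefore this map induces on homology the $k$--preserving part of the Khovanov edge map. The cube filtration of $X$ thus has as its $E^1$ page the annular Khovanov complex of $\overline L$, with $a=k/2$. Finally $\gr=\gr^w-a$, which is $\delta-k/2$ up to a shift.
\end{proof}

\section{Identification with Knot Floer Homology}\label{sec:Cable}

Let $L^n$ be the closure of $T^n$. Then $L^n$ consists of $n$ parallel copies of $K$, and the axis $B$ is a meridian of the solid torus containing them.

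\begin{theorem}\label{thm:Cable}
For a suitable framing of the cable, $\HFL(L^n\cup B)$ is nonzero in two $a$--gradings which differ by $n$. In one of them it is isomorphic to $\HFK(K)$, with $\gr=\bM-n\bA$ up to a shift.
\end{theorem}

\subsection{A Heegaard diagram}
Our diagram resembles those used for braids in \cite{BVV}. Start with a doubly pointed diagram $(\Sigma,\ba,\bb,w,z)$ for $K$. Join $w$ to $z$ by an embedded arc $t_\alpha$ missing $\ba$, and by an embedded arc $t_\beta$ missing $\bb$, so that the two form a smooth immersed circle. Let $D$ be a small disk around $w$, drawn so that $t_\alpha$ leaves $w$ upwards and $t_\beta$ leaves it downwards.

Take $n$ close parallels of the immersed circle, and mark points $w_p,z_p$ near $w,z$ on the $p$th one. Let $E_p$ and $F_p$ be thin disk neighborhoods of the $p$th parallels of $t_\alpha$ and $t_\beta$. Add the curves $\partial E_p$ to $\ba$ and the curves $\partial F_p$ to $\bb$. Inside $D$, the disks $E_p$ and $F_q$ are disjoint for $p\neq q$, while $E_p\cap F_p$ is a bigon $G_p$ containing $w_p$. Finally, let $w_0$ and $z_0$ be the leftmost and rightmost points of $\partial D$.

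The upper half of $\partial D$ meets only $\alpha$--curves, and the lower half meets only $\beta$--curves. So the pair $(w_0,z_0)$ represents $\partial D$, and we have a diagram for $L^n\cup B$ with some framing $f$. The periodic domains missing all basepoints are the sums $\sum c_p(E_p-F_p)$. Such a domain has both multiplicities $c_p$ and $-c_p$ in $D$, so the diagram is admissible.

Let $\nu(\bx)\in\{0,\dots,n\}$ be the number of coordinates of a generator $\bx$ that lie in $D$.

\begin{lemma}\label{lem:Count}
Up to sign and a shift, $a=\nu$. The group $\HFL(L^n\cup B)$ is nonzero for $\nu=0$ and for $\nu=n$.
\end{lemma}

\begin{proof}
For $\phi\in\pi_2(\bx,\by)$, the number $n_{z_0}(\phi)-n_{w_0}(\phi)$ is the intersection number of $\partial\phi$ with the upper half of $\partial D$. This equals the intersection number of the $\alpha$--part of $\partial\phi$ with all of $\partial D$, which is $\pm(\nu(\bx)-\nu(\by))$.

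Let $s_1,\dots,s_n$ and $t$ be the variables of $L^n$ and $B$, and put $s=s_1\cdots s_n$. By the satellite formula, the Alexander polynomial of $L^n\cup B$ is $\Delta_K(s)(ts^f-1)^{n-1}$. The Euler characteristic of $\widehat{HFL}(L^n\cup B)$ is this polynomial times $(1-t)\prod_p(1-s_p)$ \cite{OSlink}. Its span in $t$ is $n$, so $\widehat{HFL}$ is nonzero for $\nu=0$ and $\nu=n$. The complex for $\widehat{HFL}$ is obtained from ours by setting all $x_p$ to zero, and this operation preserves acyclicity.
\end{proof}

\subsection{The extremal grading}

\begin{proof}[Proof of Theorem \ref{thm:Cable}]
We compute the summand $\nu=n$. A generator there consists of a generator $\bx$ of $\widehat{CFK}(K)$ and one corner of each bigon $G_p$.

Let $\phi$ be a domain between two such generators, with $n_{w_0}(\phi)=0$. Subtract multiples $\epsilon_p\in\{0,\pm1\}$ of the $G_p$ to remove the corners in $D$. The boundary of what remains contains $\partial E_p$ and $\partial F_p$ only as whole circles. Hence
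\[
\phi=\phi_0+\sum_{p=1}^n\bigl(\epsilon_pG_p+e_pE_p+f_pF_p\bigr),
\]
where $\phi_0$ is a domain in the diagram for $K$ with $n_w(\phi_0)=0$. We have
\begin{equation}\label{eq:mult}
n_{w_p}(\phi)=\epsilon_p+e_p+f_p,\qquad n_{z_p}(\phi)=n_z(\phi_0)+e_p+f_p .
\end{equation}

We first compute the grading. The bigon $G_p$ has index one and covers one basepoint, so its two corners have the same grading. A domain $\phi_0$ from $\bx$ to $\by$ vanishes on $D$, so by Lipshitz's formula \cite{Lip} it has the same index in both diagrams. Therefore
\[
\gr(\bx)-\gr(\by)=\mu(\phi_0)-n\cdot n_z(\phi_0)=(\bM-n\bA)(\bx)-(\bM-n\bA)(\by).
\]

To compute the homology we introduce a filtration. For a monomial times a generator, let $\Phi$ be the degree of the monomial plus the number of $p$ for which the generator uses the initial corner of $G_p$. By \eqref{eq:mult}, a term of the differential with domain $\phi$ raises $\Phi$ by
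\[
\sum_p\bigl(n_{w_p}(\phi)+n_{z_p}(\phi)-\epsilon_p\bigr)=\sum_p\bigl(e_p+f_p+n_{z_p}(\phi)\bigr).
\]
The numbers $e_p$ and $f_p$ are local multiplicities of $\phi$ in $D$. So every summand is nonnegative when $\phi$ has a holomorphic representative, and $\Phi$ is a filtration. It is finite in each grading.

The terms preserving $\Phi$ have $e_p=f_p=0$ and $n_z(\phi_0)=0$. Their domains are disjoint unions of $\phi_0$ and some of the bigons. In index one, such a domain is either a single bigon or $\phi_0$ alone. In the second case the holomorphic curves are those of the diagram for $K$, together with constant strips in $D$. So the associated graded complex is
\[
\widehat{CFK}(K)\otimes\bigotimes_{p=1}^n\Bigl(\Z_2[x_p]\xrightarrow{\ x_p\ }\Z_2[x_p]\Bigr).
\]
Its homology is $\HFK(K)$, and lies entirely in the level $\Phi=0$. There can be no further differentials. Together with Lemma \ref{lem:Count}, this proves the theorem.
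\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Graded}]
Apply Theorem \ref{thm:Annular} to $L^n$. By \eqref{eq:top}, the $E^2$ page is supported in $-n/2\leq k/2\leq n/2$. So the two gradings of Theorem \ref{thm:Cable} are the two ends of this interval. At either end the $E^2$ page is $\Kh_n(\overline K)$, and $\gr$ differs from $\delta$ by a constant. Restrict the spectral sequence to the end at which $E^\infty\cong\HFK(K)$.
\end{proof}

\section{Splitting the Cable}\label{sec:Split}

Batson and Seed's deformation \cite{BS} was extended to tangles by Gujral and Levine \cite{GL}, and to annular links by Martin \cite{Martin}. We apply it to the strands of the cable.

\begin{proposition}\label{prop:Split}
For $m,m'\geq1$ there is a spectral sequence from $\Kh_{m+m'}(K)$ to $\Kh_m(K)\otimes\Kh_{m'}(K)$.
\end{proposition}

\begin{proof}
Let $T$ be a tangle diagram whose components have weights $\omega\in\Z_2$. At a crossing $c$, let $d_c$ be the saddle map from the $0$--resolution to the $1$--resolution, and let $d_c^*$ be the reverse saddle map. On $CV(T)$ define
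\[
\partial=\sum_c\bigl(d_c+(\omega_{\rm over}(c)+\omega_{\rm under}(c))\,d_c^*\bigr).
\]
Saddles at different crossings commute. Also $d_cd_c^*+d_c^*d_c$ is the sum of the dots on the two edges of the overstrand at $c$, and equally of the understrand. Hence $\partial^2$ telescopes along each component, leaving a weighted sum of dots at the endpoints of $T$. These act by zero, so $\partial^2=0$.

Before $V$ is applied, the same formula defines a curved complex of dotted cobordisms. Its homotopy type is invariant under Reidemeister moves \cite[Section 3]{GL}. So $H_*(CV(T),\partial)$ is an invariant of the weighted tangle. Furthermore, a crossing between strands of different weights contributes $d_c+d_c^*$. Switching such a crossing therefore leaves $(CV(T),\partial)$ unchanged.

Take $T=T^{m+m'}$, with weight $1$ on the first $m$ strands and weight $0$ on the others. Switch crossings so that the first group always passes over the second, and pull the two groups apart. We obtain $T^m$ and $T^{m'}$ side by side. In that diagram $\partial$ is the ordinary differential, with homology $V(T^m)\otimes V(T^{m'})$.

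In the original diagram, $d_c$ preserves $j$ and $d_c^*$ lowers it by two. The filtration by $j$ gives the required spectral sequence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Tensor}, existence]
Repeated use of Proposition \ref{prop:Split} leads from $\Kh_n(\overline K)$ to
\[
\Kh_1(\overline K)^{\otimes n_0}\otimes\Kh_{n_1}(\overline K)\otimes\dots\otimes\Kh_{n_r}(\overline K).
\]
Now treat one factor at a time. On the first $n_0$ factors use the spectral sequence from $\Kh_1(\overline K)$ to $\HFK(K)$ \cite[Theorem 1.1]{Nahm}. On the others use Theorem \ref{thm:GW}. Finally, $\HFK(K)^{\otimes n}\cong\HFK(\#^nK)$ by \cite{OSknot}.
\end{proof}

\section{Two-Bridge Knots}\label{sec:TwoBridge}

Since $\dim\HFK(K)\geq\det(K)$, the remaining assertions of Theorem \ref{thm:Tensor} follow from the next bound.

\begin{proposition}\label{prop:TwoBridge}
If $K$ is a two-bridge knot, then $\dim\Kh_n(K)\leq\det(K)^n$.
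\end{proposition}

In this section we ignore grading shifts. For a complex $Y$ over Bar-Natan's category, $V(Y)$ denotes the homology of its image under $V$.

\subsection{Finite projectors}
Let $P_n$ be the Cooper--Krushkal projector, and let $e_1,\dots,e_{n-1}$ be the Temperley--Lieb generators. Hogancamp \cite[Sections 1.1 and 1.3]{Hog} defines complexes $Q_n$ for $n\geq2$, and complexes $\cK_n=(\cK_{n-1}\sqcup1)\otimes Q_n$, where $\cK_1$ is a single strand. They have the following properties.
\begin{enumerate}
\item $Q_n$ is an iterated cone of two copies of each of $(P_{n-1}\sqcup1)\,e_{n-1}\cdots e_l$ for $1\leq l\leq n$. The product is empty when $l=n$.
\item $Q_n$ is the cone of an endomorphism of $P_n$. It categorifies $1-q^{2n}$ times the Jones--Wenzl projector.
\item $\cK_n$ kills turnbacks on both sides, and hence absorbs $P_n$ and braids. It slides over and under strands, up to homotopy equivalence.
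\end{enumerate}
By (1), $\dim V(Q_n)\leq2$, and by (2) equality holds. Therefore
\begin{equation}\label{eq:Kn}
\dim V(\cK_n)=2^{n-1}.
\end{equation}

We also need a bound for the rotations of $\cK_n$. Let $\pi$ be any matching of the $2n$ boundary points by $n$ parallel chords. Let $V_\pi$ be the functor $V$, rotated so that $\pi$ plays the role of the identity tangle.

\begin{lemma}\label{lem:Rotate}
For every such $\pi$, $\dim V_\pi(\cK_n)\leq2^{n-1}$.
\end{lemma}

\begin{proof}
The case $n=1$ is clear, so let $n\geq2$. Number the boundary points cyclically, with $1,\dots,n$ along the bottom. By (1) and (3), $\cK_n$ is an iterated cone of two copies each of $Y_1,\dots,Y_n$. Here $Y_l$ is $\cK_{n-1}$ together with a short arc joining the points $l$ and $l+1$.

The matching $\pi$ has exactly two chords joining adjacent points, and they are antipodal. So exactly one $l\in\{1,\dots,n\}$ has $(l,l+1)\in\pi$. For this $l$ we have $V_\pi(Y_l)=V_{\pi'}(\cK_{n-1})$, where $\pi'$ is $\pi$ without that chord. For every other $l$ the short arc backtracks, and $V_\pi(Y_l)=0$. The lemma follows by induction.
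\end{proof}

\subsection{Cabled rational tangles}
The following is a version of Yamada's expansion of a cabled crossing \cite{Yamada}; compare the twist rules in \cite{SW}.

Consider tangles whose endpoints form four clusters of equal size, labelled NW, NE, SW and SE. Call two such tangles \emph{equivalent} if they become isotopic after braids are attached to the individual clusters. Let $u$ be the operation that adds two outermost arcs NW--NE and SW--SE. Let $v$ add two outermost arcs NW--SW and NE--SE. These operations commute and preserve equivalence. We identify the monomial $u^hv^{n-h}$ with the crossingless tangle it produces from the empty one. Let $C_m$ be the $m$--cable of a crossing of either sign.

\begin{lemma}\label{lem:Twist}
\begin{enumerate}
\item The two resolutions of the northernmost crossing of $C_m$ are equivalent to $uC_{m-1}$ and $vC_{m-1}$.
\item Attaching $C_n$ to the bottom of $u^hv^{n-h}$ gives a tangle equivalent to $u^hC_{n-h}$. Attaching it on the right gives one equivalent to $v^{n-h}C_h$.
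\end{enumerate}
\end{lemma}

\begin{proof}
In (1), the untouched strands form $C_{m-1}$. The two new arcs pass under its upper bundle and over its lower bundle, so they lie in a plane between the two bundles. Pull them out to the boundary within this plane. Every crossing left outside $C_{m-1}$ then belongs to a braid at one cluster.

For the first case of (2), the vertical strands form $C_{n-h}$. The $h$ nested bottom arcs again lie between its two bundles, and they have acquired a single cabled curl. Pull them down past $C_{n-h}$ and undo the curl. This leaves only braids at SW and SE. The second case is symmetric.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:TwoBridge}]
Write $K$ as the numerator closure of the standard alternating rational tangle of fraction $p/q$, where $0<q<p=\det(K)$. Removing the last crossing leaves a rational tangle $R$ of fraction $(p-q)/q$. Outside $R$, the knot consists of an arc from NE to SW and an arc from SE to NW, and these cross once. Cut the second arc open near NW. Take the $n$--cable, and insert $\cK_n$ on the first arc.

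For a tangle $S$ with four clusters of size $n$, replace the cable $R^n$ by $S$ in this diagram. Let $\varphi(S)$ be the dimension of $V$ of the resulting complex. Sliding $\cK_n$ to the end of the cable and using \eqref{eq:Kn} gives
\begin{equation}\label{eq:phi}
\varphi(R^n)=2^{n-1}\dim\Kh_n(K).
\end{equation}
A braid at any cluster can be slid either into $\cK_n$ or to an end of the cable. So $\varphi$ depends only on the equivalence class of $S$. By the skein exact sequence, $\varphi$ is subadditive when a crossing is resolved.

Next we claim that $\varphi(u^hv^{n-h})\leq2^{n-1}$. Pull the cable carrying $\cK_n$ across the SE cluster, into the central region of $u^hv^{n-h}$. It now crosses only the bundle NE--SE, near NE, and the bundle SW--SE, near SW. These bundles are continuations of its own strands. Up to isotopy, the crossings form braids adjacent to the two sides of $\cK_n$, and they are absorbed. What remains is $\cK_n$, joined to the $2n$ endpoints by disjoint arcs. Lemma \ref{lem:Rotate} proves the claim.

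The tangle $R$ is built from a crossingless tangle by attaching crossings at the bottom and on the right. Resolve the cabled crossings of $R^n$ in that order. Braids at the clusters slide outwards along the cables, so they may be discarded at each stage. Record the resulting crossingless tangles, with multiplicity, as a polynomial in $u$ and $v$.

By Lemma \ref{lem:Twist}, a crossing at the bottom acts on this polynomial by $v\mapsto u+v$, and a crossing on the right acts by $u\mapsto u+v$. On linear forms these are the steps of the continued fraction of $R$. So the final polynomial is $(qu+(p-q)v)^n$, whose coefficients sum to $p^n$. Hence $\varphi(R^n)\leq2^{n-1}p^n$, and \eqref{eq:phi} completes the proof.
\end{proof}

\section{Comparison with the Branched Cover}\label{sec:Maslov}

Grigsby and Wehrli derived their genus inequalities from \cite[Conjecture 7.1]{GW}. That conjecture asserts that $\delta$ descends, in the spectral sequence of Theorem \ref{thm:GW}, to a lift of the relative Maslov grading of the branched cover. The inequalities are true by Corollary \ref{cor:Genus}, but the conjecture as stated is not.

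\begin{proposition}\label{prop:False}
Conjecture 7.1 of \cite{GW} fails for the tangle $T^1$ of the pretzel knot $P(-3,5,7)$.
\end{proposition}

\begin{proof}
The standard pretzel diagram has Turaev genus one. So the reduced Khovanov homology occupies at most two $\delta$--gradings \cite{CKS}.

Up to orientation, the double branched cover is the Brieskorn sphere $\Sigma(3,5,7)$. It has only one Spin$^c$ structure, so the relative Maslov grading is defined on the whole group. By \cite{OSplumb}, $HF^+(-\Sigma(3,5,7))$ is the sum of a tower starting in degree $-2$ and three rank one summands, in degrees $-2$, $0$ and $0$. Hence $\widehat{HF}$ is nonzero in the four degrees $-2,-1,0,1$. It cannot be a graded subquotient of a group supported in two gradings.
\end{proof}

Two questions are left open. First, we have not determined the overall shift in Theorem \ref{thm:Graded}; the theorems of Dowlin and Nahm for $n=1$ are likewise stated for relative gradings. Second, the maps $d_c^*$ of Section \ref{sec:Split} preserve $\delta$ instead of lowering it, so the spectral sequences of Theorem \ref{thm:Tensor} are not $\delta$--graded. We do not know a common refinement of the two theorems.

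\end{document}
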